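\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{defn}[theo]{{\sc Definition}}
\newtheorem{conj}[theo]{{\sc Conjecture}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title[Slowly growing eigenfunctions]{Riemannian manifolds with slowly growing eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Toth and Zelditch proved that a quantum integrable Laplacian of finite complexity with uniformly bounded eigenfunctions comes from a flat metric. How much growth can be allowed, and is quantum integrability needed? We show that sup norms of size $o(\lambda^{1/6})$ at frequency $\lambda$ already force flatness, with no condition on the singularities, and that this threshold is sharp. On surfaces we replace quantum by classical integrability and drop the assumption on multiplicities, the only exceptions being surfaces whose geodesics are all closed. Finally, in any dimension and with no integrability, one Diophantine elliptic closed geodesic forces growth of order $\lambda^{1/6-\epsilon}$ in every orthonormal eigenbasis.
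\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

We study what slow growth of eigenfunctions says about a compact connected Riemannian manifold $(M,g)$ of dimension $n\ge2$ and its geodesic flow $G^t$. Eigenfunctions are $L^2$-normalized and indexed by frequency: $\Delta\phi=\lambda^2\phi$. Following Toth and Zelditch \cite{TZ1}, let $L^\infty(\lambda,g)$ be the largest sup norm of an eigenfunction of frequency $\lambda$. Let $\ell^\infty(\lambda,g)$ be the infimum of $\max_j\|\phi_j\|_\infty$ over the orthonormal bases of the eigenspace. Both quantities are bounded on a generic flat torus. The following questions are raised in \cite[\S4]{TZ1}.

\begin{itemize}
\item {\bf Problem}: {\it Find the rate of growth below which $(M,g)$ has to be flat.}
\item {\bf Problem}: {\it Can growth of eigenfunctions be deduced from the classical dynamics alone, for instance from integrability of $G^t$ or from one stable closed geodesic?}
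\end{itemize}

We call $G^t$ {\it completely integrable} if there are smooth functions $p_1,\dots,p_n$ on $T^*M-0$, homogeneous of degree one, such that
\begin{itemize}
\item $\{p_i,p_j\}=0$;
\item $dp_1,\dots,dp_n$ are independent on a dense open set;
\item $|\xi|_g=K(p_1,\dots,p_n)$, with $K$ smooth and homogeneous on $\R^n-0$.
\end{itemize}
We write $\cP=(p_1,\dots,p_n)$ for the moment map and $\Phi_t$, $t\in\R^n$, for the joint flow. The system has {\it finite complexity} if the number of $\Phi$-orbits in a level of $\cP$ is uniformly bounded. The Laplacian is {\it quantum completely integrable} if the $p_j$ are the principal symbols of commuting self-adjoint operators $P_j\in\Psi^1(M)$ of which $\sqrt\Delta$ is a polyhomogeneous function.

The main theorem of \cite{TZ1} assumes quantum integrability and finite complexity. It deduces flatness from $L^\infty(\lambda,g)=O(1)$, or from $\ell^\infty(\lambda,g)=O(1)$ together with bounded multiplicities, and it has a version for Schr\"odinger operators. A second proof is given in \cite{TZ3}. In \cite{TZ2} the same authors obtained growth of order $\lambda^{1/4-\epsilon}$ for non-flat quantum integrable Laplacians whose singular orbits are non-degenerate in the sense of Eliasson. Donnelly \cite{Do} has related bounds under a circle symmetry. These are the strongest earlier results of this kind known to us, and each of them relies on operators which commute with $\Delta$.

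Our first result finds the exact threshold when nothing is assumed about the singular orbits.

\begin{theo}\label{QCI}
Suppose that $\Delta$ is quantum completely integrable.

(a) If $g$ is not flat, every orthonormal basis of joint eigenfunctions contains an infinite sequence with $\|\phi_j\|_\infty\ge c\lambda_j^{1/6}$, $c>0$. Hence $L^\infty(\lambda,g)=o(\lambda^{1/6})$ implies that $g$ is flat.

(b) In each dimension $n\ge2$ there is a non-flat real analytic example with $L^\infty(\lambda,g)=O(\lambda^{1/6})$.

More generally, let $P_1=h^2\Delta+V,P_2,\dots,P_n$ be commuting self-adjoint semiclassical pseudodifferential operators with classical symbols. Let $E$ be a regular value of $p_1=|\xi|^2+V$ such that $dp_1,\dots,dp_n$ are independent on a dense subset of $X_E=\{p_1=E\}\neq\emptyset$. Fix $0<\delta<1$.

(c) If the joint eigenfunctions with energy in $[E-h^{1-\delta},E+h^{1-\delta}]$ have sup norms $o(h^{-1/6})$, then $E>\max V$ and $(E-V)g$ is flat. If this holds at two different energies, then $g$ is flat and $V$ is constant.
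\end{theo}

When multiplicities are bounded, $L^\infty$ and $\ell^\infty$ are comparable, so (a) applies to both. By (b), the exponent $1/4$ of \cite{TZ2} is false without non-degeneracy.

The next two results have purely classical hypotheses. They apply to each individual eigenbasis, whatever the multiplicities.

\begin{theo}\label{SURF}
Let $(M,g)$ be a surface with completely integrable geodesic flow. Assume either that the system has finite complexity or that $g$ is real analytic. Let $V\in L^\infty(M)$ be real. Suppose that $\Delta+V$ has one orthonormal eigenbasis, $(\Delta+V)\phi_j=\lambda_j^2\phi_j$, such that
$$\|\phi_j\|_\infty=O(\lambda_j^{1/6-\epsilon})\qquad(j\to\infty)$$
for some $\epsilon>0$. Then either $g$ is flat, or all geodesics are closed and $M$ is $S^2$ or $\R P^2$.
\end{theo}

Conjecture 4.3 of \cite{TZ1} predicts that classical integrability and bounded eigenfunctions of $\Delta+V$ imply flatness. Under the finite complexity hypothesis of that paper, Theorem \ref{SURF} proves a stronger statement for every surface which has a non-closed geodesic. The exponent cannot be raised above $1/6$, by the example of Theorem \ref{QCI}(b). The second alternative cannot be omitted, because the round sphere has eigenbases bounded by a power of $\log\lambda$ \cite{V}.

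Call a primitive closed geodesic {\it Diophantine elliptic} if its linear Poincar\'e map has eigenvalues $e^{\pm2\pi i\alpha_1},\dots,e^{\pm2\pi i\alpha_{n-1}}$, where $\alpha\in\R^{n-1}$ satisfies
\begin{equation}\label{DIO}
|v\cdot(1,\alpha)|\ge c|v|^{-C}\qquad(v\in\Z^n-0)
\end{equation}
for some $c,C>0$. Almost every $\alpha$ has this property.

\begin{theo}\label{ELL}
Let $(M,g)$ be any compact Riemannian manifold with a Diophantine elliptic closed geodesic. For each $\epsilon>0$, each orthonormal eigenbasis of $\Delta$ and all large $\lambda$,
$$\frac1{\#\{j:\lambda_j\le\lambda\}}\sum_{\lambda_j\le\lambda}\|\phi_j\|_\infty^2\ \ge\ \lambda^{1/3-\epsilon}.$$
In particular, $\ell^\infty(\lambda,g)$ is not $O(\lambda^{1/6-\epsilon})$ for any $\epsilon>0$.
\end{theo}

It is suggested in \cite[\S4.3]{TZ1} that a stable elliptic orbit forces unbounded eigenfunctions, and the rate $\lambda^{(n-1)/4}$ is conjectured in \cite{TZ2}. Theorem \ref{ELL} proves the first prediction under (\ref{DIO}), at a polynomial rate, but it does not reach the conjectured exponent. No twist condition is needed, and nothing is assumed about the rest of the flow.

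We describe the proof first in the quantum integrable case. If $g$ is not flat, the theorem of Burago and Ivanov yields an open family of invariant tori whose projections to $M$ have critical points. A ball of radius $r$ about such a point carries a fraction $r^n$ of the torus, and it projects into a box of volume $r^{n+1}$. We show that a joint eigenfunction which charges the torus obeys this picture down to $r=\lambda^{-1/3}$. Its square is therefore at least $c\lambda^{1/3}$ somewhere. Singular levels of $\cP$ play no role.

Without commuting operators, the same argument only produces large quasimodes. As Arnold \cite{A} pointed out, a quasimode may be spread over many eigenfunctions. By Weyl's law, however, this cannot happen to all the quasimodes if $\lambda^{n-\epsilon}$ of them have well separated quasi-eigenvalues. Proving this separation is an arithmetic problem. For Theorem \ref{SURF} we reduce it to Huang's bound \cite{Hu} for rational points near a surface. For Theorem \ref{ELL} we show that large clusters would give the Birkhoff normal form a resonance with rational function coefficients. Such a resonance would persist at the closed geodesic, contrary to (\ref{DIO}).

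We end with the origins of these methods. The use of \cite{BI}, and of the trace formula to charge a torus, comes from \cite{TZ1}. The size $\lambda^{1/6}$ at a fold is classical \cite{Du}; see \cite{CC,GW} for recent upper bounds at caustics. Gomes and Hassell \cite{GH} combined spacing of quasi-eigenvalues with Weyl's law to prove scarring for almost every member of certain KAM families in dimension two. Here there is no parameter to vary. Lemma \ref{DET} adapts the determinant method of Bombieri and Pila \cite{BP}, in a rigid analytic form close to that of Binyamini and Kato \cite{BK}.

\section{Background}

\subsection{Liouville tori and conjugate points}

A {\it Liouville torus} is a compact $n$-dimensional orbit of $\Phi$. It is Lagrangian, and it has a neighbourhood fibred by such tori and carrying action-angle variables. Let $\pi:T^*M\to M$ be the projection. In this subsection the geodesic flow is included as the case $V=0$, $E=1$, $X_E=S^*M$.

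The map $\cP|_{X_E}$ takes values in a hypersurface of $\R^n$, and it is a submersion on a dense open set. By Sard's theorem the regular levels are dense in $X_E$. Their components are Liouville tori. The density hypothesis of Theorem \ref{QCI}(c) follows from finite complexity: if it failed, the constant rank theorem would give a level of dimension greater than $n$.

\begin{defn}
A Liouville torus has a {\em persistent caustic} if $\pi|_{\Lambda'}$ has a critical point for every Liouville torus $\Lambda'$ in some neighbourhood of it in $T^*M$.
\end{defn}

\begin{theo}\cite{BI}\label{HOPF}
A Riemannian torus with no conjugate points is flat.
\end{theo}

\begin{prop}\label{EXIST}
Unless $E>\max V$ and $g_E=(E-V)g$ is flat, some component of a regular level of $\cP$ in $X_E$ has a persistent caustic. If $E>\max V$, every Liouville torus in $X_E$ which carries a $g_E$-geodesic with conjugate points has a persistent caustic.
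\end{prop}

\begin{proof}
Since $E$ is regular, $E\ne\max V$. If $\pi|_\Lambda$ has no critical point, it is a covering of $M$. This is impossible at energies below $\max V$, so we may assume $E>\max V$. The orbits of energy $E'$ near $E$ are then the geodesics of $g_{E'}$, up to parametrization.

Suppose that a Liouville torus $\Lambda\subset X_{E'}$ covers $M$. Over the universal cover of $M$, each sheet of $\Lambda$ is the graph of an exact form $dB$ with $|dB|_{g_{E'}}=1$. The orbits on this sheet are gradient lines of $B$, so they minimize length and have no conjugate points (cf.\ \cite[\S3.3]{TZ1}). Having conjugate points is an open condition on the initial covector and on the metric. This proves the second statement. Since regular levels are dense, it also proves the first when $g_E$ has conjugate points.

If $g_E$ is non-flat without conjugate points, then no torus covers $M$, by Theorem \ref{HOPF}. In that case $\pi|_\Lambda$ has a critical point for every Liouville torus $\Lambda$.
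\end{proof}

\subsection{Families of closed geodesics on surfaces}

Let $n=2$ and let $G^t$ be completely integrable. In a conic neighbourhood of a Liouville torus we use the homogeneous actions $I_j=\frac1{2\pi}\oint_{\gamma_j}\xi\,dx$. They range over an open cone $\mathcal C\subset\R^2-0$, and $|\xi|_g=H(I)$ with $H$ homogeneous of degree one. The geodesics on the torus $\Lambda_I$ are closed exactly when $\nabla H(I)$ has rational direction.

\begin{prop}\label{ZOLL}
Assume that the system has finite complexity or that $g$ is analytic. Suppose that $g$ is not flat and that every torus with a persistent caustic consists of closed geodesics. Then $G^L=\mathrm{Id}$ for some $L>0$, and $M$ is $S^2$ or $\R P^2$.
\end{prop}

\begin{proof}
Near a torus with a persistent caustic, the direction of $\nabla H$ is everywhere rational, hence constant. By homogeneity $H$ is linear there, so the minimal period of the geodesics is locally constant. Such a torus exists by Proposition \ref{EXIST}. Thus for some $L>0$ the interior $Z$ of $\{z\in S^*M:G^Lz=z\}$ is non-empty. If $g$ is analytic, then $Z=S^*M$.

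Now assume finite complexity, and let $\Sigma\subset S^*M$ be the critical set of $\cP$. By Sard's theorem $\cP(\Sigma)$ is a compact null subset of a curve, so its topological dimension is at most zero. Each fibre of $\cP|_\Sigma$ is a finite union of orbits of dimension at most one. By Hurewicz's theorem on closed maps, $\dim\Sigma\le1$, and therefore $S^*M-\Sigma$ is connected \cite[Theorems VI 7 and IV 4]{HW}. It is also dense. So it suffices to show that each $z\in\overline Z-\Sigma$ belongs to $Z$.

We have $G^Lz=z$ and $dG^L_z=\mathrm{Id}$, so all geodesics starting near $z$ have conjugate points. Near the level of $z$, replace the generators by $(|\xi|_g,F)$, where $F$ is a suitable linear combination of $p_1,p_2$. This does not change the orbits. Choose a short curve $z(s)$ in $S^*M$ with $z(0)=z$ and $F(z(s))=F(z)+s$. The map $(t,s)\mapsto\Phi_tz(s)$ is a local diffeomorphism at the origin. Consequently the non-zero periods of the points $z(s)$ are bounded away from $0$. Also, there is a smooth family of periods $T(s)=(T_1(s),T_2(s))$ of $z(s)$ with $T(0)=(L,0)$.

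Suppose that $T_2$ does not vanish identically near $0$. Then $T_2\ne0$ on a small open interval $J$, with $T_2=0$ at one endpoint $s_1$. The set of $s\in J$ for which the orbit of $z(s)$ is a torus is open, and it is non-empty by Sard's theorem. Let $J'$ be one of its components. The tori with $s\in J'$ have persistent caustics, so their geodesics have a common period $L'$. At an endpoint $s$ of $J'$ lying in $J$, the periods $(L',0)$ and $T(s)$ would be independent, and the orbit would again be a torus. Hence $J'=J$.

The lattice generated by $(L',0)$ and $T(s)$ has covolume tending to zero as $s\to s_1$. By Minkowski's theorem it contains arbitrarily short non-zero periods, which is a contradiction. So $T_2=0$ near $0$. Since length is constant in a smooth family of closed geodesics, $T_1=L$ near $0$, and $z\in Z$.

Finally, when $G^L=\mathrm{Id}$, no geodesic of the universal cover minimizes beyond length $L$. The universal cover is therefore compact.
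\end{proof}

\subsection{Semiclassical calculus}

For $0\le\delta<1/2$, let $S_\delta$ consist of the symbols supported in a fixed compact subset of $T^*M$ with $|\partial^\beta a|\le C_\beta h^{-\delta|\beta|}$. Let $\Psi_\delta$ be the corresponding class of operators. We say that an operator is {\it supported} in a set if its full symbol is, up to $O(h^\infty)$. We use the following standard facts \cite{Zw}, uniformly on bounded subsets of $\Psi_\delta$.
\begin{itemize}
\item Operators in $\Psi_\delta$ are bounded on $L^2$.
\item Each step in the composition formula gains $h^{1-2\delta}$. It gains $h^{1-\delta}$ if one factor is in $\Psi_0$.
\item If $P\in\Psi_0$ is classical and self-adjoint, conjugation by $e^{itP/h}$ for bounded $t$ preserves $\Psi_\delta$ and moves supports by the Hamilton flow.
\end{itemize}
In particular, a sum of $h^{-O(1)}$ such operators whose supports have bounded overlap is bounded on $L^2$.

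\subsection{Quasimodes on Liouville tori}\label{MASLOV}

We recall Maslov's construction \cite{Du,CV} in the notation of \S1.2. Let $\mathcal C'$ be a closed subcone of $\mathcal C$. There is a Maslov shift $\nu\in\frac14\Z^2$ with the following property. For large $m\in(\Z^2+\nu)\cap\mathcal C'$, put $h=1/H(m)$. Then there is a normalized Lagrangian state $u_m$, microlocalized on $\Lambda_{hm}\subset S^*M$, whose symbol is the invariant half-density. Suppose that a semiclassical operator $P$ has zero subprincipal symbol, and has principal symbol $f(I)$ near these tori. The transport equation then gives
\begin{equation}\label{WKB}
\|(P-f(hm))u_m\|\le Ch^2,
\end{equation}
uniformly in $m$. This applies to $h^2\Delta$ and to self-adjoint Weyl quantizations of cutoffs of $I_1,I_2$. No Diophantine condition is needed at this order.

\subsection{Normal form at an elliptic closed geodesic}

Let $\gamma$ be Diophantine elliptic, and scale $g$ so that its length is $2\pi$. On $(\R/2\pi\Z)\times\R^{n-1}$ take coordinates $(s,y)$ with dual variables $(\sigma,\eta)$. Near the cone $\Gamma=\{y=\eta=0,\ \sigma>0\}$ put
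$$J_0=D_s,\qquad J_i=\tfrac12(D_s^{-1}D_{y_i}^2+y_i^2D_s-1)\quad(1\le i\le n-1).$$
The following quantum Birkhoff normal form is due to Guillemin \cite{G}. See also Zelditch \cite[Theorem B]{Z}, where the transverse variables are rescaled.

\begin{theo}\label{QBNF}
After adjusting the $\alpha_i$ by signs and integers, there are $\beta\in\R$ and real polynomials $Q_k$ of degree at most $k+1$ with the following property. Put
\begin{equation}\label{KAPPA}
\kappa_D(\ell,q)=\ell+\alpha\cdot q+\beta+\sum_{k=1}^DQ_k(q)\ell^{-k}.
\end{equation}
For each $D$ there is a homogeneous Fourier integral operator $W$, microlocally unitary near $\Gamma$ and carrying $\Gamma$ to the cone over $\gamma$, such that $W^*\sqrt\Delta\,W=\kappa_D(J)+R_D$ near $\Gamma$. For $0\le j\le D$, the term of degree $1-j$ in the symbol of $R_D\in\Psi^1$ vanishes on $\Gamma$ to order at least $2(D+1-j)$.
\end{theo}

Fix $0<\epsilon<1/5$ and let
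$$\cB_\lambda=\{m=(\ell,q)\in\Z^n:\ \lambda\le\ell\le2\lambda,\ \ \lambda^{1-\epsilon}\le q_i\le2\lambda^{1-\epsilon}\}.$$
On $\cB_\lambda$ the $k$th term of the sum in (\ref{KAPPA}) and its gradient are bounded by $C_k\lambda^{1-\epsilon(k+1)}$. Let $D(\lambda)\to\infty$ so slowly that $\sum_{k\le D(\lambda)}C_k\le\lambda^\epsilon$, and write $\kappa=\kappa_{D(\lambda)}$. For every fixed $D$ we then have
\begin{equation}\label{TRUNC}
|\kappa-\kappa_D|+|\nabla\kappa-\nabla\kappa_D|=O(\lambda^{1-\epsilon D})\quad\hbox{on }\cB_\lambda.
\end{equation}

Let $e_m$ be the normalized product of $e^{i\ell s}$ and the $q$th Hermite function of $\sqrt\ell\,y$, so that $Je_m=me_m$. For $m\in\cB_\lambda$, a monomial of degree $k$ in $y$ and $D_y/\ell$ maps $e_m$ to a function of norm $O(\lambda^{-\epsilon k/2})$. Hence $e_m$ is microlocalized on $\Gamma$, and
$$\|R_De_m\|\le C\sum_{j=0}^{D+1}\lambda^{1-j-\epsilon(D+1-j)}.$$
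Together with (\ref{TRUNC}), this gives
\begin{equation}\label{BEAM}
\|(\sqrt\Delta-\kappa(m))We_m\|=O(\lambda^{1-\epsilon D})\qquad(m\in\cB_\lambda).
\end{equation}

\section{Concentration on caustics}

\subsection{A lower bound at an arbitrary caustic}

All three theorems use the next lemma. It makes no assumption on the type of the singularity, and it allows the torus to degenerate slowly.

Fix classical self-adjoint operators $P_1,\dots,P_n\in\Psi_0$ with principal symbols $p=(p_1,\dots,p_n)$. Let $\Phi_t$ be the composition of their Hamilton flows at times $t_1,\dots,t_n$. Fix also $\chi\in C_0^\infty(T^*M)$, a metric on $T^*M$, and $C_0\ge1$.

\begin{lem}\label{CAUSTIC}
Let $h^{1/10}\le\tau\le1$, let $\Lambda\subset p^{-1}(b)$ be an embedded $n$-torus, and let $z_0$ be a critical point of $\pi|_\Lambda$. Assume:

(i) $\Lambda=\{\Phi_t(z_0):|t|\le C_0\}$, and $|\sum a_jdp_j(z_0)|\ge\tau|a|$ for all $a\in\R^n$;

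(ii) $|p-b|\ge\tau\dist(\cdot,\Lambda)$ on the support of $\chi$;

(iii) $\|u\|\le2$, \ $\|\Op(\chi)u\|\ge C_0^{-1}$, and $\|(P_j-b_j)u\|\le C_0h^{1+n/2}$ for all $j$.

\noindent Then $\|u\|_\infty^2\ge c\,\tau^{n+1}h^{-1/3}$ for $h<h_0$, where $c,h_0>0$ depend only on the fixed data.
\end{lem}

\begin{proof}
Put $r=h^{1/3}$ and choose coordinates with $z_0=(0,\xi_0)$. Let $\psi\in C_0^\infty(\{|x|<2\})$ be radial and equal to $1$ for $|x|\le1$. Set
$$A_\rho=\psi(x/\rho)\,\psi((hD-\xi_0)/\rho)\,\psi(x/\rho),\qquad\rho\in\{r,4r\}.$$
These operators lie in $\Psi_{1/3}$. They are uniformly bounded on $L^\infty$, since the middle factor is convolution with a function of bounded $L^1$ norm. Let $U_t=\prod_je^{-it_j(P_j-b_j)/h}$. By (iii),
\begin{equation}\label{INV}
\|U_tu-u\|\le Ch^{n/2}\qquad(|t|\le C_0).
\end{equation}

{\it Step 1: $\|A_ru\|\ge cr^{n/2}$.} By (i), $\Lambda$ is a Lipschitz image of a ball in $\R^n$. Fix a small $c_1>0$. We can then find $O(r^{-n})$ real symbols $f_k$, bounded in $S_{1/3}$, with $\sum f_k^2=1$ on a $cr$-neighbourhood of $\Lambda$. We take them supported in balls of radius $c_1r$, with bounded overlap, centred at points $\Phi_{t_k}(z_0)$.

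If $c_1$ is small, $U_{t_k}^*\Op(f_k)U_{t_k}$ is supported in $\{|x|,|\xi-\xi_0|\le r/2\}$. Composing it with $A_r$ therefore changes it by $O(h^\infty)$. By (\ref{INV}),
$$\|\Op(f_k)u\|\le C\|A_ru\|+Ch^{n/2}.$$

On the support of $f=\chi(1-\sum f_k^2)$ we have $|p-b|\ge c\tau r\ge ch^\delta$, where $\delta=13/30$. So $f=\sum g_j(p_j-b_j)$ with $g_j=f(p_j-b_j)|p-b|^{-2}\in h^{-\delta}S_\delta$. It follows that
$$\Op(f)u=\sum_j\Op(g_j)(P_j-b_j)u+O(h^{1-2\delta})=o(1).$$
The operator $Q=\sum\Op(f_k)^*\Op(f_k)$ is non-negative and bounded, and $\Op(\chi)=\Op(\chi)Q+\Op(f)+O(h^{1/3})$. Hence
$$c\le\|Qu\|^2\le C\langle Qu,u\rangle\le Cr^{-n}(\|A_ru\|^2+h^n),$$
which proves the claim.

{\it Step 2: $\|A_{4r}u\|\le C\tau^{-n}r^{n/2}$.} By (i) and Taylor's formula, $\dist(\Phi_tz_0,\Phi_{t'}z_0)\ge c\tau|t-t'|$ for $|t|,|t'|\le c\tau$. So there are at least $c(\tau^2/r)^n$ values of $t$ for which the operators $U_tA_{4r}U_t^*$ have disjoint supports. The sum of $\|U_tA_{4r}U_t^*u\|^2$ over these values is bounded. By (\ref{INV}), each of the norms equals $\|A_{4r}u\|+O(h^{n/2})$. The claim follows.

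{\it Step 3: the caustic.} Rotate the coordinates so that $dx_1$ vanishes on $T_{z_0}\Lambda=\ker dp(z_0)$. Then $dx_1=\sum a_jdp_j(z_0)$, and $|a|\le C/\tau$ by (i). The function $x_1-\sum a_j(p_j-b_j)$ vanishes to second order at $z_0$, and all its derivatives are $O(1/\tau)$. Moreover $[P_j,A_r]\in(h/r)\Psi_{1/3}$, and $h/r=r^2$. Therefore
$$x_1A_r=\sum_ja_jA_r(P_j-b_j)+\tau^{-1}r^2B,$$
where $B$ is bounded in $\Psi_{1/3}$ and supported in $\{|x|,|\xi-\xi_0|\le2r\}$. In particular $B=BA_{4r}+O(h^\infty)$. For $v=A_ru$, Steps 1 and 2 now give
$$\|x_1v\|\le C\tau^{-1}\big(h^{1+n/2}+r^2\|A_{4r}u\|\big)\le C\tau^{-n-1}r^2\|v\|.$$
By Chebyshev's inequality, half of the mass of $v$ lies in $\{|x|\le2r,\ |x_1|\le C\tau^{-n-1}r^2\}$. This set has volume at most $C\tau^{-n-1}r^{n+1}$, while $\|v\|^2\ge cr^n$. Thus $\|v\|_\infty^2\ge c\tau^{n+1}/r$. Since $\|v\|_\infty\le C\|u\|_\infty$, the lemma follows.
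\end{proof}

\subsection{Charge of Liouville tori}

Consider a quantum integrable system as in Theorem \ref{QCI}, using the operators $hP_j$ in the homogeneous case. Let $\{\phi_k\}$ be an orthonormal basis of joint eigenfunctions, with joint eigenvalues $b_k(h)\in\R^n$. The next lemma is the charge estimate of \cite[\S2.3]{TZ1}. We repeat the argument to show that it does not use finite complexity.

\begin{lem}\label{CHARGE}
Let $b$ be a regular value of $\cP$, let $\chi\in C_0^\infty$ equal $1$ near a component of $\cP^{-1}(b)$, and let $0<\delta<1$. There is $c>0$ such that, for each small $h$, some $k$ satisfies $|b_k(h)-b|\le h^{1-\delta}$ and $\|\Op(\chi)\phi_k\|\ge c$.
\end{lem}

\begin{proof}
Let $\zeta\ge0$ be a non-zero Schwartz function on $\R^n$ whose Fourier transform is supported close to $0$. The joint trace formula (\cite{Ch}, \cite[\S2.3]{TZ1}) states that, for $A$ of order zero with principal symbol $a$,
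$$\sum_k\zeta\Big(\frac{b_k(h)-b}h\Big)\langle A\phi_k,\phi_k\rangle\longrightarrow c_\zeta\int_{\cP^{-1}(b)}a\,d\omega_b\qquad(h\to0).$$
Here $c_\zeta>0$, $\omega_b$ is the Liouville measure, and the sum runs over the $b_k(h)$ in a fixed compact neighbourhood of $b$. The terms with $|b_k(h)-b|>h^{1-\delta}$ contribute $O(h^\infty)$. The limits for $A=\Op(\chi)^*\Op(\chi)$ and for $A=\mathrm{Id}$ are both positive and finite. Comparing the two sums proves the lemma.
\end{proof}

\section{Separation of quasi-eigenvalues}

\subsection{Integrable surfaces}

We use the following case of \cite[Theorem 1]{Hu}.

\begin{theo}\label{HUANG}
Let $\mathcal S\subset\R^3$ be a compact smooth surface, possibly with boundary, with nowhere vanishing Gaussian curvature. For $0<\delta<1/2$, the number of $(a,q)\in\Z^3\times\Z$ with $1\le q\le Q$ and $\dist(a/q,\mathcal S)\le\delta/q$ is $O_{\mathcal S,\epsilon}(\delta Q^3+Q^{2+\epsilon})$.
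\end{theo}

\begin{prop}\label{SEP2}
Let $H>0$ be smooth and homogeneous of degree one on a connected open cone $\mathcal C\subset\R^2-0$, and let $\nu\in\frac14\Z^2$. Suppose that $\nabla H$ has irrational direction at some point. Then there is a closed subcone $\mathcal C'$ with the following property. For each $\epsilon>0$ there are $c>0$ and arbitrarily large $\lambda$ for which $(\Z^2+\nu)\cap\mathcal C'$ contains at least $c\lambda^{2-\epsilon}$ points whose values $H(m)$ lie in $[\lambda,2\lambda]$ and are $c/\lambda$-separated.
\end{prop}

\begin{proof}
A closed subcone with interior contains $\asymp\lambda^2$ points of $\Z^2+\nu$ with $\lambda\le H\le2\lambda$.

\medskip\noindent{\bf Case 1: $H$ is linear.} Then $H=a(m_1+\theta m_2)$ with $\theta$ irrational. If $Q$ is the denominator of a continued fraction convergent of $\theta$, then $|k_1+\theta k_2|\ge1/(2Q)$ for all $k\in\Z^2-0$ with $|k_2|<Q$. We take $\lambda$ to be a small fixed multiple of $Q$ and keep all the points.

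\medskip\noindent{\bf Case 2: $H$ is not linear.} After changing the sign of $m_1$ if necessary, choose a small $\mathcal C'$ near which $m_1>0$ and $H=m_1f(m_2/m_1)$ with $f'f''\ne0$. Let $\psi=f^{-1}$, so that $\psi'\psi''\neq0$. The Hessian of $\psi\circ H$ is
$$\psi'\,\nabla^2H+\psi''\,dH\otimes dH.$$
The first form has rank one, with the radial direction as its kernel. Since $dH$ does not vanish in that direction, the sum is non-degenerate. So the graph $\mathcal S$ of $\psi\circ H$ has non-zero curvature.

Suppose that two of our points satisfy $|H(m)-H(m')|\le1/\lambda$. Then
$$|m_2/m_1-\psi(H(m'/m_1))|\le C\lambda^{-2}.$$
Apply Theorem \ref{HUANG} to a compact piece of $\mathcal S$, with $a=4(m_1',m_2',m_2)$, $q=4m_1$, $Q=C\lambda$ and $\delta=C/\lambda$. It shows that there are $O(\lambda^{2+\epsilon})$ such pairs. Divide $[\lambda,2\lambda]$ into intervals of length $1/\lambda$. By the Cauchy--Schwarz inequality, at least $c\lambda^4/\lambda^{2+\epsilon}$ of them contain a value $H(m)$. Choose one value from every second occupied interval.
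\end{proof}

\subsection{Elliptic closed geodesics}

We return to $\kappa$ and $\cB_\lambda$ from \S1.5. Our goal is:

\begin{prop}\label{SEPN}
There is $N$ such that, for every $\lambda\ge N$, the set $\cB_\lambda$ contains at least $\#\cB_\lambda/N$ points whose values $\kappa(m)$ are $\lambda^{-N}$-separated.
\end{prop}

Suppose that this is false. For each $N$ choose $\lambda_N\ge N$ at which the statement fails. We work in the ultrapower ${}^*\R$ with respect to a non-principal ultrafilter on $\mathbb N$, and we write $\lambda$ for the class of $(\lambda_N)$. It is enough to find a standard integer $N_0$ and an internal subset of $\cB_\lambda$ which satisfies the statement with $N_0$. Indeed, by \L o\'s's theorem the statement would then hold at $\lambda_N$ for some $N\ge N_0$.

\subsubsection{A non-archimedean field}

The ultrapower lets us treat errors of size $O(\lambda^{-\infty})$ as zero. Call $x\in{}^*\R$ {\it moderate} if $|x|\le\lambda^A$ for some standard $A$, and {\it negligible} if $|x|\le\lambda^{-A}$ for all standard $A$. Moderate numbers modulo negligible ones form Robinson's field $\F$. It is complete for the non-archimedean absolute value
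$$|x|_*=\exp\operatorname{st}(\log|x|/\log\lambda),$$
where $\operatorname{st}$ is the standard part \cite{LR}. The ring $\Z_\lambda$ of moderate elements of ${}^*\Z$ embeds in $\F$, and $|x|_*\ge1$ for its non-zero elements. Let $\K\subset\F$ be its fraction field. Condition (\ref{DIO}) implies that
\begin{equation}\label{INDEP}
1,\alpha_1,\dots,\alpha_{n-1}\ \hbox{ are linearly independent over }\K.
\end{equation}
By (\ref{TRUNC}), for $m\in\cB_\lambda$ the images of $\kappa(m)$ and $\nabla\kappa(m)$ are the limits in $\F$ of $\kappa_D(m)$ and $\nabla\kappa_D(m)$.

A subset of a hyperfinite set is {\it null} if it has Loeb measure zero, that is, if it lies in internal sets of arbitrarily small relative cardinality. Countable unions of null sets are null. By Keisler's Fubini theorem, so is a countable intersection of internal subsets of a product, provided all its sections are null \cite{LW}.

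\subsubsection{Rational points and analytic equations}

Let $T=\F\langle x_1,\dots,x_s\rangle$ be the Tate algebra of power series whose coefficients tend to zero, with the Gauss norm \cite{Bo}. Call $S\subset\K^s$ {\it admissible} if there are standard constants $\rho<1$ and $A$ such that each $x\in S$ satisfies $\max|x_i|_*\le\rho$ and has a common denominator in $\Z_\lambda$ of size at most $\lambda^A$. Let $I(S)\subset T$ be the ideal of series which vanish on $S$.

\begin{lem}\label{DET}
Let $S$ be infinite and admissible, and suppose that $\fp=I(S)$ is prime. Then the Zariski closure $Z$ of $S$ over $\K$ is irreducible. For every $x\in S$, the space
$$\mathcal T_x=\{w\in\F^s:\ df(x)w=0\hbox{ for all }f\in\fp\}$$
has dimension at least $\dim Z$.
\end{lem}

\begin{proof}
The ideal of $Z$ is $\fp\cap\K[x]$, which is prime. Let $e$ be the Krull dimension of $T/\fp$; it is positive because $S$ is infinite. All maximal ideals of this affinoid domain have height $e$, and $\mathcal T_x$ is its Zariski tangent space at $x$. So $\dim\mathcal T_x\ge e$, and it suffices to prove that $\dim Z\le e$.

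Otherwise some $e+1$ of the coordinates are algebraically independent on $S$. Let $\mu=\binom{d+e+1}{e+1}$ be the number of monomials of degree at most $d$ in these coordinates. There are $\mu$ points of $S$ at which these monomials have a determinant $\Theta\ne0$. Clearing denominators gives
\begin{equation}\label{LOWER}
|\Theta|_*\ge\exp(-Ad\mu).
\end{equation}

By Noether normalization \cite[\S2.2]{Bo}, $T/\fp$ is a finite module over $\F\langle y_1,\dots,y_e\rangle$. The $y_i$ are obtained by substitutions of the form $x_i\mapsto x_i\pm x_j^k$ with $k\ge1$, so $|y_i|_*\le\rho$ on $S$. Choose module generators $g_1,\dots,g_l\in T$ of norm at most one. By the open mapping theorem, every monomial agrees on $S$ with a convergent series
$$\sum_{i\le l}\ \sum_{a\in\mathbb N^e}c_{ia}\,g_i\,y^a,\qquad|c_{ia}|_*\le C,$$
where $C$ does not depend on the monomial. Expand $\Theta$ by multilinearity. A term vanishes unless its $\mu$ indices $(i,a)$ are distinct. For distinct indices and large $\mu$, the sum of the $|a|$ is at least $c\mu^{1+1/e}$. Hence
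$$|\Theta|_*\le C^\mu\rho^{c\mu^{1+1/e}}.$$
Comparison with (\ref{LOWER}) gives $\mu^{1/e}\le C'd$. This is false for large $d$, since $\mu\ge cd^{e+1}$.
\end{proof}

We obtain prime ideals in the following way. Suppose that certain non-empty sets are called {\it large}, and that whenever a union of two sets is large, so is one of them. Since $T$ is Noetherian, a large set has a large subset $S$ for which $I(S)$ is maximal among all such choices. Any series which vanishes on a large subset of $S$ then belongs to $I(S)$. In particular $I(S)$ is prime. We call such an $S$ {\it reduced}.

\subsubsection{Clusters come from resonances}

Call $m\in\cB_\lambda$ {\it resonant} if the components of $\nabla\kappa(m)\in\F^n$ are linearly dependent over $\K$. Put $R=\lfloor\lambda^{1-\epsilon/2}\rfloor$.

\begin{lem}\label{CLUSTER}
Each fibre of $\kappa:\cB_\lambda\to\F$ contains only finitely many non-resonant points.
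\end{lem}

\begin{proof}
Suppose that the fibre through $m_0$ contains infinitely many, and use the variable $x=(m-m_0)/R$. Since $\kappa=\ell+O(\lambda^{1-\epsilon})$ on $\cB_\lambda$, we have $x=O(\lambda^{-\epsilon/2})$ on the fibre. So these points form an admissible set. The $k$th term of the sum in (\ref{KAPPA}) lies in $\F\langle x\rangle$ and has norm at most $|R|_*|R/\lambda|_*^k$. Therefore $\kappa$ is given by an element of $\F\langle x\rangle$.

Pass to a reduced subset $S$, with ``large'' meaning infinite. Its Zariski closure $Z$ has positive dimension, and $S$ contains a smooth point $x$ of $Z$. We have $\mathcal T_x\subset T_xZ\otimes_\K\F$, and Lemma \ref{DET} forces equality. Since $\kappa-\kappa(m_0)\in I(S)$, the differential of $\kappa$ annihilates the non-zero space $T_xZ\subset\K^n$. So this point is resonant, which is a contradiction.
\end{proof}

\subsubsection{Resonances are rare}

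We need an effective form of Hilbert's irreducibility theorem \cite{W,PS}.

\begin{theo}\label{HIT}
Let $F\in\Z[X,Y]$ be irreducible, of total degree $d$, and monic of degree at least two in $Y$. Suppose that its coefficients are bounded by $\mathcal H$. For every $\delta>0$, the number of integers $1\le\ell\le B$ such that $F(\ell,Y)$ has a rational root is $O_{d,\delta}(\mathcal H^\delta B^{1/2+\delta})$.
\end{theo}

\begin{lem}\label{RARE}
The resonant points form a null subset of $\cB_\lambda$.
\end{lem}

\begin{proof}
For a standard integer $A$, let $\mathcal R_A$ be the set of $m$ such that $v\cdot\nabla\kappa(m)$ is negligible for some $v\in\Z_\lambda^n$ with $0<|v|\le\lambda^A$. The resonant set is $\bigcup_A\mathcal R_A$. Each $\mathcal R_A$ is a countable intersection of internal sets. So we may fix $A$ and $q$, and it is enough to show that $\{\ell:(\ell,q)\in\mathcal R_A\}$ is null. Suppose that it is not.

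Put $t=R/\ell$. Since $|q_i/R|_*<1$, termwise differentiation of (\ref{KAPPA}) shows that $\nabla\kappa(\ell,q)=\omega(t)$, where
$$\omega\in\F\langle t\rangle^n,\qquad\omega(0)=(1,\alpha).$$
The components of $\omega$ are linearly independent over $\K(t)$. Indeed, a relation could be scaled to have polynomial coefficients which do not all vanish at $t=0$, and this would contradict (\ref{INDEP}).

For each $\ell$ in our set choose one relation $v$, and form the point $(t,w)$ with $w=v/\lceil\lambda^{A+1}\rceil$. These points form an admissible subset of $\K^{1+n}$. Pass to a reduced subset $S$, where ``large'' now means that the set of values of $\ell$ is not null. Let $\fp$ and $Z$ be as in Lemma \ref{DET}. The fraction field of $T/\fp$ contains $\K(Z)=\K(t,w)$. It also contains the fraction field $\mathbb L$ of $\F\langle t\rangle$, because a non-zero element of $\F\langle t\rangle$ has only finitely many zeros. In this field,
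\begin{equation}\label{REL}
w\cdot\omega(t)=0,\qquad w\ne0.
\end{equation}
We prove two facts about these subfields.

\medskip\noindent{\it (1) $\K(t)$ is algebraically closed in $\K(Z)$.} Otherwise some $y\in\K(Z)$ is algebraic of degree at least two over $\K(t)=\K(\ell)$. After multiplying $y$ by an element of $\Z_\lambda[\ell]$, we may assume that its monic minimal polynomial $F(\ell,Y)$ lies in $\Z_\lambda[\ell,Y]$. By Gauss's lemma and Gelfond's inequality for the height of a factor, a factorization of $F$ over ${}^*\mathbb Q$ would give one over $\Z_\lambda$. So $F$ is irreducible over ${}^*\mathbb Q$.

Since $S$ is reduced, a denominator of $y$ vanishes on $S$ only for a null set of $\ell$. At every other point of $S$, the value of $y$ is a root of $F(\ell,Y)$ in $\K\subset{}^*\mathbb Q$. But $F$ has standard degree and moderate coefficients. By Theorem \ref{HIT} and \L o\'s's theorem, at most $\lambda^{2/3}$ values of $\ell$ admit such a root. This contradicts the largeness of $S$.

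\medskip\noindent{\it (2) $\K(Z)$ and $\mathbb L$ are free over $\K(t)$.} Number the coordinates so that $w_1,\dots,w_j$ is a transcendence basis of $\mathbb L(w)$ over $\mathbb L$. For $i>j$, clear denominators in the minimal polynomial of $w_i$. In characteristic zero this gives
$$F_i\in\fp\cap\F\langle t\rangle[w_1,\dots,w_j,w_i],\qquad\partial F_i/\partial w_i\notin\fp.$$
Since $\fp$ is prime, there is a point $x\in S$ at which none of these derivatives vanishes. The $n-j$ differentials $dF_i(x)$ are independent, so $\dim\mathcal T_x\le j+1$. By Lemma \ref{DET},
$$\operatorname{trdeg}_{\K(t)}\K(Z)=\dim Z-1\le j=\operatorname{trdeg}_{\mathbb L}\mathbb L(w).$$
This is the required freeness.

\medskip
By (1), $\K(Z)$ is a regular extension of $\K(t)$. A regular extension is linearly disjoint from any extension from which it is free \cite[\S2.6]{FJ}. By (2), the components of $\omega$ therefore remain linearly independent over $\K(Z)$. This contradicts (\ref{REL}).
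\end{proof}

\begin{proof}[Proof of Proposition \ref{SEPN}]
By Lemma \ref{RARE} there is an internal set $G$ of non-resonant points with $\#G\ge\#\cB_\lambda/2$. Consider the internal set of $N\in{}^*\mathbb N$ such that some closed interval of length $\lambda^{-N}$ contains $\kappa(m)$ for at least $N$ points $m\in G$. By Lemma \ref{CLUSTER} it contains no infinite $N$. By overspill it must omit some standard $N\ge1$.

For this $N$, select the point of $G$ with the least value of $\kappa$, discard the points whose values are within $\lambda^{-N}$ of it, and repeat. We obtain an internal set of at least $\#G/N$ points with $\lambda^{-N}$-separated values. So we may take $N_0=2N$.
\end{proof}

\section{Proof of the Theorems}

\subsection{Quantum integrable systems}

We prove parts (a) and (c) of Theorem \ref{QCI}. In (a), the metric is not flat. In (c), suppose that the first conclusion fails. Proposition \ref{EXIST} gives a regular value $b$ and a component $\Lambda$ of $\cP^{-1}(b)\subset X_E$ with a persistent caustic. Choose $\chi$ equal to $1$ near $\Lambda$ and supported in a small action-angle neighbourhood. For each small $h$, let $\phi_k$ be given by Lemma \ref{CHARGE}.

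This eigenfunction is microlocalized on $X_E$. We may therefore cut the operators off outside a neighbourhood of $X_E$, keeping them self-adjoint, with an error $O(h^\infty)$ in the eigenvalue equations. The component of $\cP^{-1}(b_k(h))$ near $\Lambda$ has a singular projection. It satisfies (i) and (ii) of Lemma \ref{CAUSTIC} with $\tau$ and $C_0$ independent of $h$. Hence
$$\|\phi_k\|_\infty\ge ch^{-1/6}.$$
In the homogeneous case $h\lambda_k\to1$, which proves (a). In the Schr\"odinger case the bound contradicts the hypothesis of (c).

Finally, suppose that $g_E$ and $g_{E'}=e^{2f}g_E$ are both flat, with $E\ne E'$. By the conformal formula for scalar curvature, $f$ is harmonic if $n=2$, and $e^{(n-2)f/2}$ is harmonic if $n>2$. So $(E'-V)/(E-V)$ is constant. Then $V$ is constant and $g$ is flat.\qed

\subsection{Sharpness of the exponent}

We prove Theorem \ref{QCI}(b). Let $\rho(x)=1-\cos x+\frac13\cos^3x$, so that $\rho>0$ and $\rho'=\sin^3x$. For $a>0$ consider the non-flat metric
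$$g=\rho(x)(dx^2+dy^2)\quad\hbox{on}\quad(\R/2\pi\Z)\times(\R/2\pi a^{-1}\Z).$$
The operators $\sqrt\Delta$ and $D_y$ form a quantum integrable system. Its joint eigenfunctions have the form $f(x)e^{iaky}$, where
$$-h^2f''=(\rho-E)f,\qquad h=1/\lambda,\quad E=(hak)^2\le\max\rho.$$
We claim that $|f(x_0)|^2\le Ch^{-1/3}\|f\|^2$, uniformly in $x_0$ and $E$.

Let $Q$ be real and range over a bounded subset of $C^\infty[-1,1]$, and let $-\hbar^2F''=QF$ with $0<\hbar\le1$. The Liouville--Green and Airy approximations \cite[Chapters 6 and 11]{O} give
\begin{align}
|F(0)|^2&\le C\|F\|^2&&\hbox{if }|Q(0)|\ge c\hbox{ or }\hbar\ge c,\label{LG}\\
|F(0)|^2&\le C\hbar^{-1/3}\|F\|^2&&\hbox{if }|Q'(0)|\ge c.\label{AIRY}
\end{align}
Away from the critical points $0$ and $\pi$ of $\rho$, the claim is (\ref{AIRY}). The two critical points are treated alike, so let $x_0$ be near $0$. Put
$$s=\max(|x_0|,h^{1/3}),\qquad N=\max(|\rho(x_0)-E|,s^4).$$
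Then $F(t)=f(x_0+st)$ solves the model equation with $Q(t)=(\rho(x_0+st)-E)/N$ and $\hbar=h/(s\sqrt N)\le1$. These $Q$ are bounded in $C^\infty$, and $\|F\|^2\le s^{-1}\|f\|^2$.

If $N>s^4$, then $|Q(0)|=1$. If $N=s^4$ and $s=h^{1/3}$, then $\hbar=1$. In both cases (\ref{LG}) proves the claim. In the remaining case, $N=s^4$ and $s=|x_0|$, so $|Q'(0)|\ge c$. Now (\ref{AIRY}) gives the factor $s^{-1}(h/s^3)^{-1/3}=h^{-1/3}$, as required.

It remains to bound the multiplicities. The periodic eigenvalues of $-f''+tf=\mu\rho f$ have multiplicity at most two, and they form analytic branches $\mu_j(t)$. By Sturm's theory a branch can meet only one other branch, so its position in the spectrum stays bounded. The min-max principle then gives $\mu_j(t)/t\to1/\max\rho$ as $t\to\infty$. Thus, for $|k|\ne|k'|$, the analytic function $\mu_i(a^2k^2)-\mu_j(a^2k'^2)$ of $a$ is not identically zero. For $a$ outside a countable set all multiplicities are therefore at most four, and $L^\infty(\lambda,g)=O(\lambda^{1/6})$.

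For $n>2$, take the product with $n-2$ circles. If their lengths are chosen successively outside countable sets, all multiplicities are at most $2^n$. The same bound follows.\qed

\subsection{Integrable surfaces}

We prove Theorem \ref{SURF}, and we may assume $\epsilon<1/6$. Suppose that neither alternative holds. By Proposition \ref{ZOLL}, some torus with a persistent caustic carries a non-closed geodesic. Choose the cone $\mathcal C$ around it so small that all of its tori have singular projections.

Let $\mathcal M$ be the set of lattice points given by Proposition \ref{SEP2}, and let $u_m$, $m\in\mathcal M$, be the quasimodes of \S\ref{MASLOV}. The numbers $\mathcal E_m=H(m)^2\le4\lambda^2$ are $c$-separated. Since $n=2$, the estimate (\ref{WKB}) for the quantized actions is the one required in Lemma \ref{CAUSTIC}(iii). That lemma, with $\tau$ fixed, and (\ref{WKB}) for $h^2\Delta$ give
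$$\|u_m\|_\infty^2\ge c\lambda^{1/3},\qquad\|(\Delta+V-\mathcal E_m)u_m\|\le C.$$

Let $E_j$ be the eigenvalue of $\phi_j$. The eigenfunction expansion of $u_m$ converges in $H^2(M)\subset C(M)$. By the Cauchy--Schwarz inequality,
$$|u_m(x)|^2\le C\sum_j\frac{|\phi_j(x)|^2}{1+(E_j-\mathcal E_m)^2}.$$
The terms with $E_j>9\lambda^2$ contribute at most $C\sum_j|\phi_j(x)|^2/(1+E_j^2)$. This is bounded uniformly in $x$, because $(\Delta+V+i)^{-1}$ maps $L^2$ to $C(M)$. So for large $\lambda$,
$$c\lambda^{1/3}\le\sum_{E_j\le9\lambda^2}\frac{\|\phi_j\|_\infty^2}{1+(E_j-\mathcal E_m)^2}.$$
Sum over $m\in\mathcal M$ and use the separation of the $\mathcal E_m$. This gives
$$c\lambda^{2+1/3-\epsilon}\le\sum_{E_j\le9\lambda^2}\|\phi_j\|_\infty^2$$
for arbitrarily large $\lambda$. By Weyl's law and the hypothesis, the right side is $O(\lambda^{2+1/3-2\epsilon})$, which is a contradiction.\qed

\subsection{Elliptic closed geodesics}

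We prove Theorem \ref{ELL}. Fix $0<\epsilon<1/5$ and take $N$ from Proposition \ref{SEPN}. Then choose $D$ with $\epsilon D\ge N+2+n/2$, and take $W$ from Theorem \ref{QBNF}. Put $h=1/\lambda$, and let $\mathcal M\subset\cB_\lambda$ be the separated set.

For $m\in\mathcal M$, let $\Pi_m$ be the spectral projection of $\sqrt\Delta$ onto the open interval $\mathcal I_m$ of length $\lambda^{-N}$ centred at $\kappa(m)$. These intervals are disjoint, and they lie in $[0,3\lambda]$. By (\ref{BEAM}), the function $u_m=\Pi_mWe_m$ satisfies
\begin{equation}\label{PROJ}
\|u_m-We_m\|\le C\lambda^{N+1-\epsilon D}\le Ch^{1+n/2}.
\end{equation}

We apply Lemma \ref{CAUSTIC} to the operators $hWJ_iW^*$, $0\le i\le n-1$. We cut them off symmetrically outside a small fixed neighbourhood of the image of $\Gamma\cap\{1\le\sigma\le2\}$. Let $\chi$ equal $1$ near that image and be supported where the cutoff has no effect. In the coordinates $s$, $\sigma$ and $z_i=\sigma^{1/2}y_i+\sqrt{-1}\,\sigma^{-1/2}\eta_i$, the principal symbols are $\sigma$ and $|z_i|^2/2$. The level $b=hm$ is the torus
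$$\Lambda=\{\sigma=h\ell,\ |z_i|^2=2hq_i\},$$
on which $|z_i|\asymp h^{\epsilon/2}$. The flows commute and are $2\pi$-periodic there. Hence (i) and (ii) hold with $\tau=ch^{\epsilon/2}$. Condition (iii) follows from (\ref{PROJ}) and $Je_m=me_m$. Finally, $\pi(\Lambda)$ lies in a thin tube around $\gamma$. So $\pi|_\Lambda$ is not a covering of $M$, and it has a critical point.

The lemma and the Cauchy--Schwarz inequality now give
$$c\lambda^{1/3-(n+1)\epsilon/2}\le\|u_m\|_\infty^2\le4\sum_{\lambda_j\in\mathcal I_m}\|\phi_j\|_\infty^2.$$
The set $\mathcal M$ has at least $c\lambda^{n-(n-1)\epsilon}$ elements. Summing over it, we find that for all large $\lambda$
$$\sum_{\lambda_j\le3\lambda}\|\phi_j\|_\infty^2\ge c\lambda^{n+1/3-2n\epsilon}.$$
Since $\epsilon$ is arbitrarily small, Weyl's law completes the proof.\qed

\section{Problems and Conjectures}

\subsection{Classically integrable systems}

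Conjecture 4.3 of \cite{TZ1} is not settled here for surfaces whose geodesics are all closed. On such a surface the values $H(m)$ fall into $O(\lambda)$ clusters, so there is no separation to exploit. Nor is it settled for $n\ge3$, where a window of the width allowed by (\ref{WKB}) contains about $\lambda^{n-2}$ eigenvalues on average. In those dimensions one must also keep $\ell^\infty$ and $L^\infty$ apart, in view of the bounded bases of spherical harmonics in the recent preprint \cite{HWZZ}.

\subsection{Elliptic orbits}

Beyond rational independence, condition (\ref{DIO}) was used only to obtain (\ref{INDEP}).

\begin{conj}
If $1,\alpha_1,\dots,\alpha_{n-1}$ are merely independent over $\mathbb Q$, the conclusion of Theorem \ref{ELL} holds along a sequence $\lambda\to\infty$.
\end{conj}

The rate $\lambda^{(n-1)/4}$ conjectured in \cite{TZ2} comes from quasimodes with bounded $q$. There are only $O(\lambda)$ of these up to frequency $\lambda$, which is too few for a comparison with Weyl's law. A proof of that rate would need control of the true spectrum near those particular quasi-eigenvalues.

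\subsection{Manifolds without stable orbits}

Each of our arguments needs invariant or almost invariant tori. They give no information in negative curvature, and they leave open whether $L^\infty(\lambda,g)=O(1)$ implies flatness for an arbitrary metric.

\end{document}
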